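\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Main Theorem}
\newtheorem*{Cov}{Covering Lemma}
\newtheorem*{Gro}{Growth Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\Sc}{\Sigma\chi^+}
\numberwithin{equation}{section}

\begin{document}

\title{The sharp entropy bound for physical measures of $C^r$ maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $C^r$ map of a compact manifold, $1<r\le\infty$, we show that Lebesgue almost every point $x$ has an empirical measure $\mu$ with
$\Sc(x)\le(1-\frac1r)h(\mu)+\frac1r\Sc(\mu)$. The weight $1/r$ is optimal for every $r$ and in every dimension. This extends Burguet's theorem for $C^\infty$ maps and proves his conjecture on regular points of $C^{1+\alpha}$ maps. We also obtain a sharp Lyapunov threshold for the existence of Sinai-Ruelle-Bowen measures, and the bound on symbolic extension entropy conjectured by Downarowicz and Newhouse for all $r>1$.
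\end{abstract}

\maketitle

\section*{Introduction}

Ruelle's inequality bounds the entropy $h(\mu)$ of an invariant measure by the sum $\Sc(\mu)$ of its positive Lyapunov exponents. Burguet \cite{B20} found that for $C^\infty$ maps the comparison is reversed if the exponents are computed at a Lebesgue typical point $x$: some empirical measure $\mu$ of $x$ satisfies $h(\mu)\ge\Sc(x)$. He showed that this fails in finite smoothness. He conjectured that its consequence for Sinai-Ruelle-Bowen measures remains true for $C^{1+\alpha}$ maps.

We determine what replaces his inequality in class $C^r$:
\[\Sc(x)\le\Big(1-\frac1r\Big)h(\mu)+\frac1r\,\Sc(\mu)\quad\text{almost surely.}\]
No assumption is made on the dimension, the critical set or the Lyapunov spectrum. Equality occurs for every $r$ and in every dimension. Entropy can thus be lost only when the derivative grows more slowly at $x$ than at typical points of $\mu$, which proves the conjecture.

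Reparametrizations in the style of Yomdin \cite{Yom}, as used in \cite{B20,BOB}, subdivide a disc equally in all directions and so lose a dimensional factor. We work instead with the linearized orbit operator. Luo and Yang \cite{LuY} recently showed that its small singular values control the covering of dynamical balls for $1<r\le2$, with the sharp constant $1/(r-1)$. Their argument approximates the dynamics to first order. To reach all $r$ we use Taylor polynomials and an algebraic covering lemma. That lemma is needed at unboundedly many scales, and the difficulty is to make its constants summable. We do this by observing the orbit more and more sparsely in time as the scale decreases.

Section 1 fixes the notation and Section 2 contains the statements. The Covering Lemma is proved in Section 3 and the Main Theorem in Section 4. Section 5 deals with Sinai-Ruelle-Bowen measures. The appendix gives the cases of equality.

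\section{Background}

\subsection{Physical measures}
Let $M$ be a compact Riemannian manifold without boundary, of dimension $d$, and let $f:M\to M$ be a $C^1$ map. We put $\mu_n^x=\frac1n\sum_{0\le l<n}\delta_{f^lx}$ and let $pw(x)$ be the set of weak-$*$ limit points of $(\mu_n^x)_n$. The basin $\mathcal B_\mu$ is the set of $x$ with $\mu^x_n\to\mu$, and $\mu$ is \textbf{physical} if $\Leb(\mathcal B_\mu)>0$.

Write a real $s>0$ as $s=j+\alpha$ with $j\ge0$ an integer and $0<\alpha\le1$. The norm $\|\cdot\|_s$ is the maximum of the supremum norms of the derivatives of order $0,\dots,j$ and of the $\alpha$-H\"older constant of the derivative of order $j$. For $1<r<\infty$, a map $g$ is $C^r$ if $\|dg\|_{r-1}$ is finite in charts. For integer $r$ this includes the usual class.

We embed $M$ isometrically in some $\R^D$ and use the Euclidean distance. We extend $f$ to a compactly supported map of $\R^D$ of the same smoothness, equal near $M$ to $f$ composed with the nearest point projection. This does not change the norms $\|\Lambda^kd_xf^n\|$ for $x\in M$ and $n\ge1$.

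\subsection{Lyapunov exponents}
For a linear map $A$ we put $\Lambda^0A=1$ and $\|\Lambda A\|=\max_{k\ge0}\|\Lambda^kA\|$. This is the product of the singular values of $A$ that exceed $1$. As in \cite{B20}, we let
\[\Sc(x)=\limsup_n\frac1n\log\|\Lambda d_xf^n\|.\]
We also use the Jacobian of the map $x\mapsto(x,fx,\dots,f^nx)$:
\[J_n(x)=\det\Big(\sum_{l=0}^n(d_xf^l)^*d_xf^l\Big)^{1/2}\ge\|\Lambda d_xf^n\|.\]
For an invariant measure $\mu$, let $\chi_1\ge\dots\ge\chi_d\ge-\infty$ be the Oseledets exponents, and put $\chi_{d+1}=-\infty$. Let $\chi_i^+(\mu)=\int\max(\chi_i,0)\,d\mu$ and $\Sc(\mu)=\sum_i\chi_i^+(\mu)$. The functions $\psi_p^k=\log\max_{0\le i\le k}\|\Lambda^idf^p\|$ are continuous, nonnegative and subadditive in $p$, and
\[\lim_p\frac1p\int\psi^k_p\,d\mu=\inf_p\frac1p\int\psi^k_p\,d\mu=\sum_{i\le k}\chi_i^+(\mu).\]
Finally $R(f)=\lim_n\frac1n\log^+\sup_x\|d_xf^n\|$. A point $x$ is \textbf{regular} if $\Sc(x)=\sup_{\mu\in pw(x)}\Sc(\mu)>0$. This is the notion of \cite{B20}, where the supremum is shown to be the strong exponent $\Sigma\lambda(x)$.

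\subsection{Sinai-Ruelle-Bowen measures}
Ruelle's inequality \cite{Rue} reads $h(\mu)\le\Sc(\mu)$. We call $\mu$ an \textbf{SRB measure} if $h(\mu)=\Sc(\mu)>0$. This is the criterion checked in \cite{B20}. Almost every ergodic component of such a measure with a positive exponent is again SRB. For ergodic measures of diffeomorphisms, the criterion is the Ledrappier-Young characterization \cite{LY} of absolute continuity along unstable manifolds.

\section{Statements}

\begin{main}
Let $f:M\to M$ be a $C^r$ map, $1<r\le\infty$. For Lebesgue almost every $x$, and for every sequence $n_j\to\infty$ along which $\mu^x_{n_j}$ has a limit $\mu$,
\[\limsup_j\frac1{n_j}\log J_{n_j}(x)\le\Big(1-\frac1r\Big)h(\mu)+\frac1r\,\Sc(\mu).\]
In particular there is $\mu_x\in pw(x)$ with
\begin{equation}\label{point}
h(\mu_x)\ge\Sc(x)-\frac{\Sc(\mu_x)-\Sc(x)}{r-1}.
\end{equation}
\end{main}

To get \eqref{point}, take a sequence that realizes $\Sc(x)$ and extract a subsequence. For $r=\infty$, \eqref{point} is the theorem of \cite{B20}. Even then the first assertion says more, since it concerns every empirical measure and the larger quantity $J_n$. Appendix A shows that the weight $1/r$ cannot be lowered. The following corollary is immediate.

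\begin{coro}
Let $\mu$ be a physical measure of a $C^r$ map, $r>1$, and let $a$ be the essential supremum of $\Sc$ on $\mathcal B_\mu$. Then $h(\mu)\ge a-\frac{\Sc(\mu)-a}{r-1}$.
\end{coro}

The next corollary refines Tsujii's theorem \cite{Tsu}. It was proved for $C^\infty$ maps and conjectured for $C^{1+\alpha}$ maps in \cite{B20}, where the cases of interval maps and surface diffeomorphisms are also indicated.

\begin{coro}
Let $f$ be a $C^{1+\alpha}$ map, $\alpha>0$.
\begin{enumerate}
\item If the regular points have positive Lebesgue measure, then $f$ has an SRB measure.
\item If the regular points in $\mathcal B_\mu$ have positive Lebesgue measure, then $\mu$ is an SRB measure.
\end{enumerate}
\end{coro}

\begin{proof}
At a regular point $\Sc(\mu_x)\le\Sc(x)$. Thus \eqref{point} and Ruelle's inequality give $h(\mu_x)\ge\Sc(x)\ge\Sc(\mu_x)\ge h(\mu_x)$, and $\Sc(x)>0$.
\end{proof}

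One can obtain SRB measures from much less than regularity.

\begin{theorem}\label{srb}
Let $f$ be a $C^r$ map, $1<r\le\infty$, and let $1\le k\le d$. The following holds for Lebesgue almost every $x$. Suppose that $\mu^x_{n_j}\to\mu$ with $n_j\to\infty$, that $\chi_{k+1}\le0$ holds $\mu$-almost everywhere, and that
\begin{equation}\label{thr}
\limsup_j\frac1{n_j}\log\|\Lambda^kd_xf^{n_j}\|>\sum_{i<k}\chi_i^+(\mu)+\frac1r\,\chi_k^+(\mu).
\end{equation}
\begin{enumerate}
\item The ergodic components of $\mu$ that are SRB measures with exactly $k$ positive exponents have positive total weight.
\item If moreover $f$ is a diffeomorphism and these components have no zero exponent, then $\mu$ is an ergodic SRB measure and $x\in\mathcal B_\mu$.
\end{enumerate}
\end{theorem}

The threshold $R(f)/r$ for SRB measures was known for surface diffeomorphisms \cite{B24} (see also \cite{BCS} for $r=\infty$) and in dimension one \cite{Del}. In higher dimension, Ben Ovadia and Burguet \cite{BOB} treat diffeomorphisms. They assume that
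\[\lambda_k(x):=\sup_p\limsup_n\frac1n\Big(\log\|\Lambda^kd_xf^n\|-\frac1p\sum_{l<n}\psi_p^{k-1}(f^lx)\Big)\]
exceeds $\frac{3k^2}{r-1}\max(R(f),R(f^{-1}))$. Condition \eqref{thr} holds along some sequence as soon as $\lambda_k(x)>R(f)/r$, and we allow critical points.

By Appendix A, equality in \eqref{thr} is not enough. The assumption on $\chi_{k+1}$ cannot be dropped either, as shown by the product of an Anosov map with a figure-eight attractor \cite{B24}. Without that assumption, \cite{BOB} constructs generalized $u$-Gibbs measures, which we do not discuss.

The Covering Lemma has one more consequence. A symbolic extension of $f$ is a subshift on a finite alphabet having $f$ as a topological factor.

\begin{theorem}\label{sex}
Every $C^r$ map, $1<r<\infty$, has a symbolic extension in which the maximal entropy of the invariant lifts of each $\mu$ is $h(\mu)+\frac{\Sc(\mu)}{r-1}$. The topological entropy of this extension is at most $\frac r{r-1}\,d\,R(f)$.
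\end{theorem}

The last bound is Conjecture 1.2 of Downarowicz and Newhouse \cite{DN}. It was known in dimension one \cite{DM}, for surface maps \cite{B12}, for three-dimensional diffeomorphisms \cite{BL}, and in all dimensions for $r\le2$ \cite{LuY}. The new case is $r>2$.

The statements for $r=\infty$ follow from those for all integers $r$. From now on $r$ is finite, and $m=\lceil r\rceil-1$.

\section{Some technical lemmas}

\subsection{Orbits with prescribed statistics}
We begin with two standard facts.

\begin{lemma}\label{std}
Let $\mu$ be invariant, $0\le k\le d$ and $\gamma,\epsilon>0$.
\begin{enumerate}
\item There is a neighborhood $V$ of $\mu$ such that for all large $p$, and all $n,x$ with $\mu_n^x\in V$,
\[\sum_{0\le i<\lfloor n/p\rfloor}\psi^k_p(f^{pi}x)\le n\Big(\sum_{i\le k}\chi_i^+(\mu)+\gamma\Big).\]
\item There is a neighborhood $V$ of $\mu$ such that for all large $n$ the set $\{x:\mu_n^x\in V\}$ is a union of at most $e^{n(h(\mu)+\gamma)}$ sets whose images under $f^0,\dots,f^n$ have diameter at most $\epsilon$.
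\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $q$ and $V$ with $\frac1q\int\psi^k_q\,d\nu<\sum_{i\le k}\chi_i^+(\mu)+\gamma/2$ for $\nu\in V$. Cutting $[0,p)$ into blocks of length $q$ in $q$ different ways gives $\psi^k_p\le\frac1q\sum_{l<p}\psi^k_q\circ f^l+2q\sup\psi^k_1$. Now sum along the orbit.

(2) Otherwise there are $n_j\to\infty$ and $(n_j+1,\epsilon/2)$-separated sets with at least $e^{n_j(h(\mu)+\gamma)}$ points, on which $\mu^x_{n_j}\to\mu$ uniformly. The averages of these empirical measures tend to $\mu$. Misiurewicz's proof of the variational principle \cite{Mis} then gives $h(\mu)\ge h(\mu)+\gamma$.
\end{proof}

\subsection{An algebraic lemma}
The next estimate is in the spirit of the theory of Vitushkin variations \cite{YC}. We need its dependence on the dimension, so we prove it.

\begin{lemma}\label{alg}
Let $G:\R^N\to\R^N$ be polynomial of degree at most $m$. Let $0<t\le1$ and let $0\le q\le N$ be an integer. Let $Z$ be the set of $u\in[-1,1]^N$ such that $G(u)\in[-1,1]^N$ and $d_uG$ has at most $q$ singular values less than $1/t$. Then $Z$ is covered by at most $e^{CN^2}t^{-q}$ cubes of side $t$, where $C$ depends only on $m$.
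\end{lemma}

\begin{proof}
The case $q=N$ is trivial, so let $k=N-q\ge1$. Let $s_1\ge\dots\ge s_N$ be the singular values of $d_uG$, and let $E_j$ be the sum of the squares of its minors of order $j$, with $E_0=1$. Then $(s_1\cdots s_j)^2\le E_j\le2^N(s_1\cdots s_j)^2$. On $U=\{E_k>0\}$ put
\[\phi(u)=|u|^2+|G(u)|^2+\frac{E_{k-1}(u)}{t^2E_k(u)}.\]
The last term lies between $2^{-N}(ts_k)^{-2}$ and $2^N(ts_k)^{-2}$. So the sublevel sets of $\phi$ are compact, and $\phi\le2N+2^N$ on $Z\subset U$. Let $\Omega=\{\phi\le5^N\}$. On $\Omega$ we have $s_k\ge10^{-N/2}/t$.

By Sard's theorem there is $\xi\in\R^N$ with $|\xi|\le1$ such that, for every $S\subsetneq\{1,\dots,N\}$, the vector $(\xi_j)_{j\notin S}$ is a regular value of $(\partial_j\phi)_{j\notin S}$. Thus for every $S$ the set
\[W_S=\{u\in U:\ \partial_j\phi(u)=\xi_j\text{ for all }j\notin S\}\]
is a submanifold of dimension $|S|$, possibly empty.

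Consider the grid of closed cubes of side $t$ with vertices in $z+t\mathbb Z^N$. If a cube $Q$ meets $Z$, let $u$ minimize $\phi(u)-\xi\cdot u$ on $Q\cap U$. Then $\phi(u)\le2N+2^N+\sqrt N\le5^N$. If $S$ is the set of $j$ with $u_j\in z_j+t\mathbb Z$, then $u\in W_S\cap\Omega$. A point lies in at most $2^N$ cubes. Averaging over $z\in[0,t)^N$ and using the area formula, we find a grid in which at most
\begin{equation}\label{grid}
2^N\sum_St^{-|S|}\vol_{|S|}(W_S\cap\Omega)
\end{equation}
cubes meet $Z$.

Fix $S$, put $i=|S|$ and $H(u)=(u,G(u))$. On any $i$-dimensional subspace, $d_uG$ has at least $i-q$ singular values that are at least $s_k$. Hence $\Jac(H|_{W_S})\ge10^{-N^2/2}t^{q-i}$ on $W_S\cap\Omega$.

On the other hand, $\Jac(H|_{W_S})\le\sum_I\Jac(H_I|_{W_S})$, where $I$ runs over the at most $4^N$ sets of $i$ coordinates. The regular preimages of a point $y$ under $H_I|_{W_S}$ are nondegenerate solutions of the $N$ polynomial equations
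\[H_I=y,\qquad E_k^2\,(\partial_j\phi-\xi_j)=0\quad(j\notin S).\]
These have degree at most $6mN$, so by B\'ezout's theorem there are at most $(6mN)^N$ such preimages. Since $|H|\le5^{N/2}$ on $\Omega$, the area formula gives
\[10^{-N^2/2}t^{q-i}\vol_i(W_S\cap\Omega)\le4^N(6mN)^N(2\cdot5^{N/2})^N.\]
It remains to insert this in \eqref{grid}.
\end{proof}

\subsection{Covering of dynamical balls}
Let $(f_l)_{l\ge0}$ be maps of $\R^D$ with $\|df_l\|_{r-1}\le K$. By the chain rule, $\|d(g\circ f_l)\|_{r-1}\le e^\kappa\|dg\|_{r-1}$ for every $g$, with $\kappa=\kappa(K,r,D)\ge1$. So every composition $g$ of $p$ of these maps has $\|dg\|_{r-1}\le e^{\kappa p}$.

An \textbf{$n$-orbit} is a sequence $\bx=(x_0,\dots,x_n)$ with $x_{l+1}=f_l(x_l)$. The distance between two $n$-orbits is $\max_l|x_l-y_l|$. Put $A_l=d_{x_l}f_l$ and $A^{(l)}=A_{l-1}\cdots A_0$, with $A^{(0)}=I$. The linearized orbit operator is
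\[L_\bx:(\R^D)^{n+1}\to(\R^D)^n,\qquad (v_l)_{0\le l\le n}\mapsto(v_{l+1}-A_lv_l)_{0\le l<n}.\]
It is onto, so it has $nD$ positive singular values $s_j$. We define the \textbf{defect} and the Jacobian of $\bx$ by
\[\Delta(\bx)=\sum_j\log^+\frac1{s_j},\qquad \mathcal J(\bx)=\det\Big(\sum_{l=0}^nA^{(l)*}A^{(l)}\Big)^{1/2}.\]
The following is \cite[Lemma 3.1]{LuY}, with $\mathcal J$ in place of the smaller $\|\Lambda A^{(n)}\|$.

\begin{lemma}\label{def}
$\Delta(\bx)\le\sum_{l<n}\log\|\Lambda A_l\|-\log\mathcal J(\bx)+Dn$.
\end{lemma}

\begin{proof}
We have $L_\bx v=P\big((v_l-A^{(l)}v_0)_{1\le l\le n}\big)$ with $P$ unipotent. The identity $\det(I+BB^*)=\det(I+B^*B)$ then gives $\prod_js_j=\mathcal J(\bx)$. By Fischer's inequality for positive definite block matrices,
\[\prod_j\max(1,s_j)^2\le\det(I+L_\bx L_\bx^*)\le\prod_l\det(2I+A_lA_l^*)\le3^{Dn}\prod_l\|\Lambda A_l\|^2.\qedhere\]
\end{proof}

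\begin{Cov}
For all $K,\gamma>0$ there is $\epsilon>0$ with the following property, for all $(f_l)$ as above, $n\ge1$, $\Delta\ge0$ and $0<\rho\le\epsilon$. Any set of $n$-orbits with diameter at most $\epsilon$ and defects at most $\Delta$ is a union of at most
\[e^{\gamma n}\big(e^{\Delta/(r-1)}\rho^{-D}\big)^{1+\gamma}\]
sets of diameter at most $\rho$.
\end{Cov}

For $r\le2$ this is essentially \cite[Theorem 4.1]{LuY}. We first pass from one scale to the next.

\begin{prop}\label{step}
Let $0<\tau<1$ with $\beta:=r-1-5\tau>0$. There are $C$ and $T_0$, depending only on $K,r,D,\tau$, such that the following holds for $T\ge T_0$. Let $X$ be a set of $n$-orbits of diameter at most $e^{-T}$. Assume that for each $\bx\in X$ the operator $L_\bx$ has at most $q$ singular values less than $e^{-\beta T}$. Then $X$ is a union of at most
\[\exp\Big((1+3\tau)\tau T(q+D)+\frac{Cn}{(\log T)^2}\Big)\]
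sets of diameter at most $e^{-(1+\tau)T}$.
\end{prop}

\begin{proof}
Let $p=\lfloor\tau^2T/\kappa\rfloor$ and $R=\lceil(\log T)^2\rceil$. Mark the time $n$ and the multiples of $p$ in $[0,n]$. Group the resulting intervals into $B=\lceil n/(pR)\rceil$ blocks, each made of at most $R$ consecutive intervals. In a block $b$ with marked times $l_0<\dots<l_{R'}$, let $g_i$ be the composition of the maps from time $l_i$ to time $l_{i+1}$. Put
\[L^b_\bx(v_0,\dots,v_{R'})=(v_{i+1}-d_{x_{l_i}}g_i\,v_i)_{0\le i<R'}.\]
Let $q_b(\bx)$ count those of its $R'D$ singular values that are less than $\frac12e^{-\beta T}$.

\emph{We claim that $\sum_bq_b(\bx)\le q$.} For $w=(w_1,\dots,w_n)$ we have $(L_\bx^*w)_l=w_l-A_l^*w_{l+1}$, with $w_0=w_{n+1}=0$. Given $w^b=(w^b_1,\dots,w^b_{R'})$, define $\tilde w^b$, supported in $(l_0,l_{R'}]$, by $\tilde w^b_{l_i}=w^b_i$ for $i\ge1$ and $\tilde w^b_l=A_l^*\tilde w^b_{l+1}$ at unmarked times. Then $L_\bx^*\tilde w^b$ equals $(L^b_\bx)^*w^b$ at the marked times of $b$ and vanishes elsewhere. The $\tilde w^b$ have disjoint supports, $|\tilde w^b|\ge|w^b|$, and each time belongs to at most two blocks. Take each $w^b$ in the span of the left singular vectors counted by $q_b$. Then $w=\sum_b\tilde w^b$ satisfies
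\[|L_\bx^*w|^2\le2\sum_b|(L^b_\bx)^*w^b|^2\le\tfrac12e^{-2\beta T}|w|^2.\]
The claim follows from the min-max principle.

Split $X$ according to the sequence $(q_b)_b$. There are at most $(RD+1)^B$ classes. Fix a class, an orbit $\mathbf y$ in it, and a block $b$. To an orbit $\bx$ of the class we associate
\[u=\big(e^T(x_{l_i}-y_{l_i})\big)_{0\le i\le R'}\in[-1,1]^N,\qquad N=(R'+1)D.\]
Let $P_i$ be the Taylor polynomial of degree $m$ at $0$ of the map $v\mapsto e^T(g_i(y_{l_i}+e^{-T}v)-y_{l_{i+1}})$. On the unit ball, the errors in value and in derivative are at most
\[e^{\kappa p-(r-1)T}\le\eta:=e^{-(r-1-\tau^2)T}.\]
Let $G(u)=\eta^{-1}(u_{i+1}-P_i(u_i))_{i<R'}$, completed by $D$ zero coordinates. For the points $u$ coming from our class, $G(u)\in[-1,1]^N$, and $d_uG$ is within distance $1$ of $\eta^{-1}L^b_\bx$ completed by zeros. Put $t=e^{-(1+2\tau)\tau T}$. For large $T$,
\[\tfrac12\eta^{-1}e^{-\beta T}-1=\tfrac12e^{(5\tau-\tau^2)T}-1\ge1/t.\]
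So $d_uG$ has at most $q_b+D$ singular values less than $1/t$. By Lemma \ref{alg}, these points $u$ lie in at most $e^{CN^2}t^{-q_b-D}$ cubes of side $t$.

Suppose two orbits of the class fall in the same cube for every block. They are $\sqrt D\,te^{-T}$-close at the marked times. At all times their distance is therefore at most $e^{\kappa p}\sqrt D\,te^{-T}$, which is at most $e^{-(1+\tau)T}$ for large $T$. As $R^2=o(T)$, the total number of pieces is at most
\[\big[(RD+1)e^{C(R+1)^2D^2}\big]^B\,t^{-q-DB}\le\exp\big((1+3\tau)\tau T(q+DB)\big)\]
for large $T$. Finally $B\le1+n/(pR)$ and $T/p\le2\kappa/\tau^2$.
\end{proof}

\begin{proof}[Proof of the Covering Lemma]
Choose $\tau$ so small that $\beta>0$ and
\[(1+4\tau)(1+\tau)\frac{r-1}\beta\le1+\gamma.\]
Let $T_j=(1+\tau)^jT_0$. Increase $T_0$ so that $\tau^2T_0\ge1$ and $C\sum_{j\ge0}(\log T_j)^{-2}\le\gamma$, and put $\epsilon=e^{-T_0}$. Let $J$ be the least index with $e^{-T_J}\le\rho$. Then $\sum_{j<J}\tau T_j\le T_J\le(1+\tau)\log(1/\rho)$.

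Let $q_j(\bx)$ be the number of singular values of $L_\bx$ less than $e^{-\beta T_j}$. A singular value $s$ is counted only if $T_j<\beta^{-1}\log(1/s)$. Since $\tau T_j=T_{j+1}-T_j$, this gives
\begin{equation}\label{budget}
\sum_j\tau T_j\,q_j(\bx)\le\Delta':=(1+\tau)\Delta/\beta.
\end{equation}
The number of sequences $(q_j)_{j<J}$ obeying \eqref{budget} is at most
\[e^{\tau\Delta'}\prod_{j<J}\sum_{q\ge0}e^{-\tau^2T_jq}\le e^{\tau\Delta'}2^J\le e^{\tau(\Delta'+T_J)}.\]
For each of them, apply Proposition \ref{step} successively at $T_0,\dots,T_{J-1}$. This cuts the corresponding set of orbits into at most $\exp((1+3\tau)(\Delta'+DT_J)+\gamma n)$ sets of diameter at most $\rho$. The product of the two bounds is as required, by the choice of $\tau$.
\end{proof}

\subsection{Local volume}

\begin{lemma}\label{vol}
For all $K,\gamma>0$ there is $\epsilon>0$ such that the following holds for $n$ large, depending on $K$ and $\gamma$. Let $A,S\in\R$. Let $X$ be a set of $n$-orbits of diameter at most $\epsilon$, on which $\sum_{l<n}\log\|\Lambda A_l\|\le S$ and $\log\mathcal J\ge A$. Then the initial points of these orbits form a set of outer Lebesgue measure at most
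\[\exp\Big(-A+\frac{S-A+Dn}{r-1}+\gamma n\Big).\]
\end{lemma}

\begin{proof}
Assume $X\ne\emptyset$. By Lemma \ref{def} and $\mathcal J\ge1$, the defects are at most $\Delta:=\min(S-A+Dn,(\kappa+1)Dn)$. Let $\alpha=\min(1,r-1)$ and $\rho=e^{-\kappa n/\alpha}$. Both $\Delta$ and $\log(1/\rho)$ are $O(n)$, with constants depending only on $K,r,D$. So the Covering Lemma, applied with a smaller $\gamma$, cuts $X$ into at most $e^{\gamma n/2}e^{\Delta/(r-1)}\rho^{-D}$ sets of diameter at most $\rho$.

Fix $\bx$ in one of them. For any other $\bx'$ in it and any $l\le n$, Taylor's formula gives
\[|A^{(l)}(x_0'-x_0)|\le\rho+e^{\kappa n}\rho^{1+\alpha}=2\rho.\]
So $x_0'$ lies in a fixed ellipsoid of volume at most $(4\sqrt{n+1}\,\rho)^D/\mathcal J(\bx)$. Summing over the pieces proves the lemma.
\end{proof}

\section{Proof of the Main Theorem}

We prove a version along discs, which is needed again in Section 5. Put $\Theta(\mu)=(1-\frac1r)h(\mu)+\frac1r\Sc(\mu)$. For a $C^r$ map $\sigma:[0,1]^k\to M$ with $k\le d$, put
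\[J_n^\sigma(u)=\det\Big(I+\sum_{l=0}^nd_u(f^l\sigma)^*d_u(f^l\sigma)\Big)^{1/2}\ge\|\Lambda d_u(f^n\sigma)\|.\]

\begin{prop}\label{disc}
For almost every $u$, if $n_j\to\infty$ and $\mu_{n_j}^{\sigma(u)}\to\mu$, then $\limsup_j\frac1{n_j}\log J^\sigma_{n_j}(u)\le\Theta(\mu)$.
\end{prop}

The Main Theorem follows by letting $\sigma$ run over finitely many charts covering $M$, since then $J_n^\sigma(u)\ge|\det d_u\sigma|\,J_n(\sigma(u))$.

\begin{proof}[Proof of Proposition \ref{disc}]
We show that for every invariant $\mu$ and every $a>\Theta(\mu)$ there is an open neighborhood $V$ of $\mu$ for which the measure of
\[E_n=\{u:\ \mu_n^{\sigma(u)}\in V,\ J_n^\sigma(u)\ge e^{na}\}\]
decays exponentially. This is enough. Indeed, for each rational $a$, countably many of these neighborhoods cover $\{\mu:\Theta(\mu)<a\}$, and the Borel-Cantelli Lemma applies to each.

Let $\gamma>0$. Take $V$ and $p>D/\gamma$ as in Lemma \ref{std}(1) with $k=d$. Extend $\sigma$ to a compactly supported $C^r$ map $\R^k\to\R^D$. Consider the sequence
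\[f_0(u,u')=\sigma(u)\quad\text{on }\R^k\times\R^{D-k},\qquad f_l=f^p\quad(l\ge1).\]
Let $\epsilon$ be given by Lemma \ref{vol} for this sequence. Shrink $V$ so that Lemma \ref{std}(2) holds too.

Let $n'=\lfloor n/p\rfloor+1$ and consider the $n'$-orbits starting in $E_n\times[0,1]^{D-k}$. Below, implied constants do not depend on $n$. These orbits form $O(e^{n(h(\mu)+\gamma)})$ sets of diameter at most $\epsilon$, and they satisfy
\[\sum_{l<n'}\log\|\Lambda A_l\|\le n(\Sc(\mu)+\gamma)+O(1).\]
In the definition of $J_n^\sigma$, the quadratic form of index $l$ is at most a constant times that of index $p\lfloor l/p\rfloor$. Hence $\log\mathcal J\ge na-O(1)$. For large $n$ we have $Dn'\le\gamma n$, and Lemma \ref{vol} yields
\begin{align*}
\limsup_n\frac1n\log\Leb(E_n)&\le h(\mu)-a+\frac{\Sc(\mu)-a+2\gamma}{r-1}+2\gamma\\
&=\frac r{r-1}\big(\Theta(\mu)-a+2\gamma\big).
\end{align*}
This is negative for small $\gamma$.
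\end{proof}

\begin{proof}[Proof of Theorem \ref{sex}]
We use the symbolic extension theorem of Boyle and Downarowicz \cite{BD}, in the form given in \cite[Theorem 1.1]{LuY}. Let $h_\epsilon(\nu)$ be the infimum of $h(f,\nu,P)$ over finite partitions $P$ of diameter less than $\epsilon$. Let $E\ge0$ be an affine upper semicontinuous function on invariant measures such that, for every $\mu$,
\begin{equation}\label{bd}
\lim_{\epsilon\to0}\limsup_{\nu\to\mu}\,(h-h_\epsilon+E)(\nu)\le E(\mu).
\end{equation}
Then there is a symbolic extension in which the maximal entropy above each $\mu$ is $h(\mu)+E(\mu)$.

We check \eqref{bd} for $E=\Sc/(r-1)$. Given $p$ and $\gamma$, take $\epsilon$ from the Covering Lemma for the constant sequence $g=f^p$. Let $P$ have diameter less than $\epsilon$, let $\nu$ be ergodic for $g$, and put
\[\delta(\nu)=\int\log\|\Lambda dg\|\,d\nu-\Sc(g,\nu)+D.\]
By the Shannon-McMillan-Breiman theorem, the ergodic theorems and Lemma \ref{def}, for large $n$ there is a set of $\nu$-measure at least $1/2$ that meets at most $e^{nh(g,\nu,P)+o(n)}$ atoms of $\bigvee_{l\le n}g^{-l}P$ and whose $n$-orbits have defect at most $n\delta(\nu)+o(n)$. Apply the Covering Lemma in each atom, with $\rho$ fixed and arbitrarily small. Katok's entropy formula \cite{Kat} gives
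\[h(g,\nu)\le h(g,\nu,P)+\frac{1+\gamma}{r-1}\,\delta(\nu)+\gamma.\]
By ergodic decomposition this holds for every $f$-invariant $\nu$. Divide by $p$ and use $h(g,\nu,P)\le p\,h(f,\nu,P)$. Since $\gamma$ is arbitrary, the left side of \eqref{bd} is at most $\frac1{p(r-1)}\big(\int\psi_p^d\,d\mu+D\big)$. This tends to $E(\mu)$ as $p\to\infty$.

The last assertion follows from $h\le\Sc\le dR(f)$ and the variational principle.
\end{proof}

\section{Proof of Theorem \ref{srb}}

We show that the images of a $k$-disc contain large pieces of bounded geometry around a typical orbit, at a positive density of times. Then we apply Proposition \ref{disc} to the limits of these pieces. The general scheme is that of \cite{CDP,B24,BOB}, and the power $1/(r-1)$ in the control of Jacobians comes from \cite{B12,B20}. The new point is that every other loss is a random variable with a universal exponential moment.

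In this section $s=r-1$ and $\alpha=\min(1,s)$. The constants $C,C_1,c,\theta>0$ depend only on $r$ and $D$.

\subsection{Growth of discs}
Let $\rho$ be a power of two. A \textbf{standard cube of size $\rho$} is a $C^r$ map $\sigma:[0,1]^k\to M$ with two properties. First, for some projection $\pi_I$ onto $k$ coordinates, $\pi_I\sigma(u)=\pi_I\sigma(0)+\rho u$. Second, each entry of $\rho^{-1}d\sigma$ has norm $\|\cdot\|_s$ at most $2$. We write $\hat\sigma(u)=(\sigma(u),\operatorname{Im}d_u\sigma)$, a point of the bundle $\hat M$ of tangent $k$-planes.

For a $C^r$ map $g$ of $M$, put $b_j(y)=\max_{0\le i\le j}\|\Lambda^id_yg\|\ge1$ and
\[\Gamma(y,E)=\frac rs\log\Jac(d_yg|_E)-\log b_{k-1}(y)-\frac1s\log b_k(y)\le\log b_k(y).\]

\begin{Gro}
For every $g$ there is a power of two $\bar\rho$ with the following property. Let $\sigma$ be a standard cube of size $\rho\le\bar\rho$. Up to a null set, $\{\Lambda^kd(g\sigma)\ne0\}$ is a countable disjoint union of sets $O_\Psi=\Psi((0,1)^k)$, where the $\Psi:[0,1]^k\to[0,1]^k$ are embeddings. There are numbers $\xi_\Psi\ge0$ such that:
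\begin{enumerate}
\item $g\sigma\Psi$ is a standard cube of some size $\rho'\le\bar\rho$;
\item $\|d\Psi\|\le\frac12$, and $\log|\det d\Psi|$ is $\alpha$-H\"older with constant $1$;
\item $\rho'\ge e^{-\xi_\Psi}\min(\bar\rho,\rho\, e^{\Gamma(\hat\sigma(u))})$ for all $u\in O_\Psi$;
\item $\sum_\Psi e^{\theta\xi_\Psi}\Leb(O_\Psi)\le C$.
\end{enumerate}
\end{Gro}

\begin{proof}
Write $b_j$ for $b_j(\sigma(0))$. Take $\bar\rho$ so small that, for $j=k-1,k$ and on every such cube, the function $b_j(\cdot)$ varies by a factor at most $2$ and $\|\Lambda^jdg\circ\sigma\|_s\le2b_j$. Then the minors of order $j$ of $\rho^{-1}d(g\sigma)$ have norm $\|\cdot\|_s$ at most $Cb_j$. Let $w=(w_I)_I$ be the vector of minors of order $k$, with the maximum norm on coordinates. Put $v=w/(Cb_k)$, so that $\|v\|_s\le1$.

\emph{Step 1: cubes on which $w$ is almost constant.} For a subcube $Q$ of side $\ell$, let $h_Q$ be the homothety from $[0,1]^k$ onto $Q$, and let $v_Q=v(h_Q(0))$. Call $Q$
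\begin{itemize}
\item \emph{flat} if $v_Q\ne0$ and $\|v\circ h_Q-v_Q\|_s\le\frac14|v_Q|$;
\item \emph{rich} if $\sup_Q|v|\ge\ell^s$.
\end{itemize}
The top H\"older constant of $v\circ h_Q$ is at most $\ell^s$. If $Q$ is rich, the interpolation inequality for H\"older norms therefore gives $\|v\circ h_Q\|_s\le C\sup_Q|v|$. Hence there is an integer $B=B(r,D)\ge2$ such that every rich $B$-adic cube has a flat $B$-adic child, namely one containing a maximum point of $|v|$.

A point where $v\neq0$ lies in arbitrarily small flat $B$-adic cubes. So the maximal flat $B$-adic cubes partition $\{v\ne0\}$ up to a null set. For such a cube $Q$, let $\mathsf n(Q)$ be the number of its rich strict ancestors. Each time the descent through the $B$-adic tree passes a rich cube, a proportion at least $B^{-k}$ of the volume stops at the next generation. Thus
\begin{equation}\label{tail}
\sum_{\mathsf n(Q)\ge i}\Leb(Q)\le(1-B^{-k})^{i-1}.
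\end{equation}
Either $Q$ has at most $\mathsf n(Q)$ strict ancestors, or one of the $\mathsf n(Q)+1$ nearest is not rich. Since $|v|\le1$, in both cases
\begin{equation}\label{side}
\ell\ge B^{-\mathsf n(Q)-1}|v_Q|^{1/s}.
\end{equation}

\emph{Step 2: inverse branches.} Fix a maximal flat cube $Q$. Put $\omega=|w(h_Q(0))|$ and let $I$ be a coordinate attaining this maximum. On $Q$ we have $\frac34\omega\le|w_I|\le|w|\le\frac54\omega$. By Cramer's rule and flatness, $\Phi=\pi_I\,g\,\sigma\,h_Q$ is a local diffeomorphism with
\[\|(d\Phi)^{-1}\|_s\le1/\lambda,\qquad\lambda:=\frac{\rho\,\ell\,\omega}{Cb_{k-1}}.\]
Let $\rho_*$ be the largest power of two not exceeding $\min(\bar\rho,c\lambda)$, with $c$ small to be fixed. Consider the continuous maps $\psi:[0,1]^k\to(0,1)^k$ such that $\Phi\psi$ is the homothety onto a dyadic cube of side $\rho'\le\rho_*$. By uniqueness of lifts, any two of the sets $\psi((0,1)^k)$ are nested or disjoint. We keep the maximal ones and put $\Psi=h_Q\psi$.

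Let $\delta(u)$ be the distance from $u$ to the boundary of $[0,1]^k$. By lifting radial segments, $\Phi$ has an inverse branch through $u$ on the open ball of radius $\lambda\delta(u)$ around $\Phi(u)$. So the maximal sets cover almost every $u$. Moreover, if one of them has $\rho'=2^{-i}\rho_*$ with $i\ge1$, maximality forces $\lambda\delta(u)\le2\sqrt k\rho'$ almost everywhere on it. The sets with a given $i\ge0$ therefore have total measure at most $C2^{-i}$.

We have $d\psi=\rho'(d\Phi)^{-1}\circ\psi$ and $\|\rho'(d\Phi)^{-1}\|_s\le c$. Differentiating this relation repeatedly gives $\|d\psi\|_s\le Cc$. By Cramer's rule, each entry of $d(g\sigma\Psi)/\rho'$ is $0$, $1$ or $\pm(w_{I'}/w_I)\circ\Psi$ for some $I'$. Also $|\det d\Psi|=(\rho'/\rho)^k/|w_I\circ\Psi|$. By flatness, $|w_{I'}/w_I|\le2$ on $Q$, and both $(w_{I'}/w_I)\circ h_Q$ and $\log|w_I\circ h_Q/\omega|$ have norm $\|\cdot\|_s$ at most $C$. Composing with $\psi$ makes their derivatives and H\"older constants at most $1$ if $c$ is small. This proves (1) and (2).

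On $Q$, the Jacobian of $g$ along $\sigma$ is at most $C\omega$. Together with \eqref{side} this gives $\lambda\ge C^{-1}B^{-\mathsf n(Q)}\rho\,e^{\Gamma(\hat\sigma(u))}$ for $u\in Q$. So (3) holds with
\[\xi_\Psi=C+\mathsf n(Q)\log B+i\log2.\]
For small $\theta$, (4) follows from \eqref{tail} and the bound $C2^{-i}$.
\end{proof}

\subsection{Typical orbits of a disc}
Let $g=f^p$ and let $\sigma_0$ be a standard cube of size at most $\bar\rho$. We regard $([0,1]^k,\Leb)$ as a probability space and iterate the Growth Lemma. Call $u$ \emph{alive at time $t$} if $\Lambda^kd_u(g^t\sigma_0)\ne0$. Up to a null set, these points are partitioned into the images of maps $\Psi^t=\Psi_1\circ\dots\circ\Psi_t$, and $\sigma_t=g^t\sigma_0\Psi^t$ is a standard cube of size $\rho_t$.

Let $\mathcal F_t$ be the $\sigma$-algebra generated by these atoms and by all Borel sets of points not alive at time $t$. Put $u_t=(\Psi^t)^{-1}(u)$ and $z_t=\hat\sigma_t(u_t)$. Let $\xi_t=\xi_{\Psi_{t+1}}$, and $\xi_t=0$ if $u$ is not alive at time $t+1$. By (2), on each atom $u_t$ has a conditional density between $1/C$ and $C$.

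Put $\Gamma_*=1+\sup\log b_k$. Call a time $t$ \emph{good} for $u$ if $u$ is alive at time $t$ and $\rho_t>\bar\rho e^{-\Gamma_*}$. By (3), as long as $u$ is alive,
\begin{equation}\label{walk}
\log\rho_{t+1}-\log\rho_t\ge\Gamma(z_t)-\xi_t-\Gamma_*\mathbf 1_{t\text{ good}}.
\end{equation}
The standard cubes with sizes in $[\bar\rho e^{-\Gamma_*},\bar\rho]$ form a set $\mathcal S$ that is compact in the $C^1$ topology. Let $\mathcal B$ be the union of the basins of the ergodic SRB measures. Almost surely the following three properties hold.

\begin{enumerate}
\item[(a)] $\limsup_N\frac1N\sum_{t<N}\xi_t\le C_1$.
\item[(b)] For every continuous $\varphi\ge0$ on $\hat M$,
\[\liminf_N\frac1N\sum_{t<N,\ t\text{ good}}\Big(\varphi(z_t)-\frac1C\int\varphi\circ\hat\sigma_t\,d\Leb\Big)\ge0.\]
\item[(c)] $\Leb(\sigma_0^{-1}\mathcal B\mid\mathcal F_t)\to\mathbf 1_{\mathcal B}(\sigma_0(u))$.
\end{enumerate}

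Indeed, $\xi_t$ is $\mathcal F_{t+1}$-measurable and $\mathbb E(e^{\theta\xi_t}\mid\mathcal F_t)\le C$ by (4). So (a) follows from Markov's inequality and the Borel-Cantelli Lemma. Property (c) is L\'evy's zero-one law.

For (b), let $X_t=\mathbf 1_{t\text{ good}}\varphi(z_t)$. By (2) and the compactness of $\mathcal S$, the difference $X_t-\mathbb E(X_t\mid\mathcal F_{t+L})$ tends to $0$ uniformly as $L\to\infty$. Along each residue class of $t$ modulo $L$, the variables $\mathbb E(X_t\mid\mathcal F_{t+L})-\mathbb E(X_t\mid\mathcal F_t)$ are bounded martingale differences. Hence $\frac1N\sum_{t<N}(X_t-\mathbb E(X_t\mid\mathcal F_t))\to0$ almost surely, simultaneously for a countable dense set of $\varphi$. The lower bound on the conditional density now gives (b).

\subsection{Conclusion}
In a chart, $\|\Lambda^kd_xf^n\|$ is comparable to the largest Jacobian of $d_xf^n$ on a coordinate $k$-plane. We may pass to a subsequence of $(n_j)$, and the exceptional sets involved are analytic, hence measurable. By Fubini's theorem it is therefore enough to treat almost every $x$ in a smooth embedded $k$-disc $W$, under the assumption
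\[\frac1{n_j}\log\Jac(d_xf^{n_j}|_{T_xW})\to a>\sum_{i<k}\chi_i^+(\mu)+\frac1r\chi_k^+(\mu).\]
For each $p$, cover $W$ by countably many standard cubes of size at most $\bar\rho(f^p)$. We may assume that (a), (b) and (c) hold at $x$ for every $p$. Note that $x$ is alive at all times.

\emph{Good times have positive density.} Let $3\delta=\frac rs\big(a-\sum_{i<k}\chi_i^+(\mu)-\frac1r\chi_k^+(\mu)\big)>0$ and $N_j=\lfloor n_j/p\rfloor$. By Lemma \ref{std}(1) for $k-1$ and $k$, if $p$ is large then $\sum_{t<N_j}\Gamma(z_t)\ge2\delta n_j$ for large $j$. Fix such a $p>C_1/\delta$. Summing \eqref{walk}, and using (a) and $\rho_t\le\bar\rho$, we get
\[\Gamma_*\,\sharp\{t<N_j:\ t\text{ good}\}\ge\delta n_j-O(1).\]
After a diagonal extraction, the following limits exist for all $n\ge0$:
\[\hat\mu=\lim_j\frac1{N_j}\sum_{t<N_j}\delta_{z_t},\qquad
\hat\mu_n=\lim_j\frac1{N_j}\sum_{\substack{n\le t<N_j\\ t\text{ good}}}\delta_{z_{t-n}},\qquad
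\mathbf p=\lim_j\frac1{N_j}\sum_{\substack{t<N_j\\ t\text{ good}}}\delta_{\sigma_t}.\]
Here $\mathbf p$ is a nonzero measure on $\mathcal S$, we have $\hat\mu_n\le\hat\mu$, and the projection of $\hat\mu$ to $M$ is at most $p\mu$. By (b),
\begin{equation}\label{dom}
\int\hat\sigma_*\Leb\,d\mathbf p(\sigma)\le C\hat\mu_0.
\end{equation}

\emph{The limit discs are expanded.} We have $\sigma_t=g^n\sigma_{t-n}\Psi_{t-n+1}\cdots\Psi_t$. By (2), if $t\ge n$ is good then $z_{t-n}$ lies in the compact set
\[H_n=\{(y,E):\ |d_yg^nv|\ge c\,e^{-\Gamma_*}2^n|v|\text{ for all }v\in E\}.\]
The map induced by $g^n$ on $\hat M$ is continuous on $H_n$, and it sends $\hat\mu_n$ to $\hat\mu_0$. Let $Y$ be the set of $(y,E)$ such that $E$ contains a vector $v\neq0$ with $\limsup_n\frac1n\log|d_yg^nv|\le0$. A point of $H_n$ whose image lies in $Y$ is itself in $Y$. So $\hat\mu_0(Y)\le\hat\mu(Y\cap H_n)$. Each point of $Y$ lies in only finitely many $H_n$, and therefore $\hat\mu_0(Y)=0$.

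\emph{Proof of (1).} By \eqref{dom}, for $\mathbf p$-almost every $\sigma$ and almost every $u$, we have $\hat\sigma(u)\notin Y$ and the point $y=\sigma(u)$ is typical for $\mu$. In particular $y$ lies in the basin of its ergodic component $\nu$ and satisfies Oseledets' theorem with the exponents of $\nu$.

The space of vectors at $y$ with nonpositive exponent has codimension at most $k$, and it meets $\operatorname{Im}d_u\sigma$ trivially. So the two spaces are complementary, $\nu$ has exactly $k$ positive exponents, and
\[\frac1n\log\|\Lambda^kd_u(f^n\sigma)\|\to\Sc(\nu).\]
Proposition \ref{disc}, applied to $\sigma$, gives $\Sc(\nu)\le\Theta(\nu)$ for almost every $u$. That is, $h(\nu)\ge\Sc(\nu)>0$, and $\nu$ is SRB. Since the nonzero measure $\int\sigma_*\Leb\,d\mathbf p$ is at most $Cp\mu$, this proves (1).

\emph{Proof of (2).} We argue as in \cite{B24,BOB}. Take $\sigma$ as above in the support of $\mathbf p$. A subset of $\sigma$ of positive measure lies in $\mathcal B$ and in a Pesin block, and its local stable manifolds have dimension $d-k$ and are transverse to $\sigma$. These manifolds are contained in $\mathcal B$. By Pesin's absolute continuity theorem \cite[Chapter 8]{BP}, the stable holonomies of the block between $C^1$-close transversals are absolutely continuous with uniformly bounded Jacobians. So $\Leb(\sigma'^{-1}\mathcal B)$ is bounded away from zero for $\sigma'$ in a neighborhood of $\sigma$ in $\mathcal S$.

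The cubes $\sigma_t$ visit this neighborhood infinitely often, and $g^{-1}\mathcal B=\mathcal B$. Thus the conditional probabilities in (c) do not tend to $0$, and $x\in\mathcal B$. This means that $\mu$ is an ergodic SRB measure with $x\in\mathcal B_\mu$. \qed

\appendix
\section{Cases of equality for every finite $r>1$}

We adapt the example of \cite[Appendix A]{B20} to real $r$. On the circle $\R/4\mathbb Z$, let $F_0$ be a smooth real function equal to $2x$ on $[0,1]$ and to $0$ on $[3/2,2]$. For $n\ge3$, choose disjoint intervals $I_n\subset[3/2,2]$ of length $n^{-2}$. Let $\varphi_n$ be a smooth function on $[0,1]$ that vanishes near the endpoints, maps $[n^{-2},1-n^{-2}]$ affinely onto $I_{n+1}$, and satisfies $|\varphi_n^{(j)}|\le C_jn^{2j}$.

Cut $I_n$ into $N_n=\lceil2^{(n^2-n)/r}\rceil$ equal intervals. Let $F_n$ be a copy of $2^{-n^2}\varphi_n$ on each of them, after an affine change of variable, and zero elsewhere. By interpolation, the $C^r$ norm of $F_n$ is
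\[O\big(2^{-n^2}(n^4N_n)^r\big)=O(2^{-n}n^{4r}).\]
So $F=F_0+\sum_nF_n$ defines a $C^r$ circle map, in the usual sense if $r$ is an integer.

The iterate $F^{n^2+1}$ maps each of the $N_n$ affine branches in $I_n$ affinely onto $I_{n+1}$, with slope $2^{n^2/r+O(n)}$. The points of $I_3$ that follow these branches forever form a set of measure $|I_3|\prod_{n\ge3}(1-2n^{-2})>0$. Their $n$-th excursion lasts $n^2+1$ steps, and only a bounded number of these are spent outside a given neighborhood of $0$. Hence these points satisfy
\[\mu_n^x\to\delta_0,\qquad\frac1n\log|(F^n)'(x)|\to\frac{\log2}r,\]
while $h(\delta_0)=0$ and $\Sc(\delta_0)=\log2$.

Now let $1\le k\le d$. Let $f$ be the product of $F$, of multiplication by an integer $L\ge2$ on $\mathbb T^{k-1}$, and of a constant map on $\mathbb T^{d-k}$. Put $H=(k-1)\log L$. A set of positive Lebesgue measure lies in the basin of the ergodic measure $\mu=\delta_0\times\Leb\times\delta_{\mathrm{pt}}$, and on this set
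\[h(\mu)=H,\qquad\Sc(\mu)=H+\log2,\qquad\Sc(x)=H+\frac{\log2}r.\]
So \eqref{point} is an equality. Moreover $\chi_k^+(\mu)=\log2$ and $\chi_{k+1}=-\infty$, the two sides of \eqref{thr} are equal, and $\mu$ is not SRB. The Main Theorem and Theorem \ref{srb} are therefore sharp for all $r$, $d$ and $k$. These examples are not invertible, and we make no claim of optimality within diffeomorphisms.

\begin{thebibliography}{99}
\bibitem{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.
\bibitem{BOB} S. Ben Ovadia and D. Burguet, \emph{Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms}, arXiv:2506.18238.
\bibitem{BD} M. Boyle and T. Downarowicz, \emph{The entropy theory of symbolic extensions}, Invent. Math. 156 (2004).
\bibitem{B12} D. Burguet, \emph{Symbolic extensions in intermediate smoothness on surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
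\bibitem{B20} D. Burguet, \emph{Entropy of physical measures for $C^\infty$ dynamical systems}, Comm. Math. Phys. 375 (2020), 1201--1222. We refer to the version arXiv:1812.04308 of December 2018.
\bibitem{B24} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. 235 (2024).
\bibitem{BL} D. Burguet and G. Liao, \emph{Symbolic extensions for 3-dimensional diffeomorphisms}, J. Anal. Math. 145 (2021).
\bibitem{BCS} J. Buzzi, S. Crovisier and O. Sarig, \emph{Another proof of Burguet's existence theorem for SRB measures of $C^\infty$ surface diffeomorphisms}, arXiv:2201.03165.
\bibitem{CDP} V. Climenhaga, D. Dolgopyat and Ya. Pesin, \emph{Non-stationary non-uniform hyperbolicity: SRB measures for dissipative maps}, Comm. Math. Phys. 346 (2016).
\bibitem{Del} A. Delplanque, \emph{Hyperbolic absolutely continuous invariant measures for $C^r$ one-dimensional maps}, arXiv:2410.23021.
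\bibitem{DM} T. Downarowicz and A. Maass, \emph{Smooth interval maps have symbolic extensions: the antarctic theorem}, Invent. Math. 176 (2009).
\bibitem{DN} T. Downarowicz and S. Newhouse, \emph{Symbolic extensions and smooth dynamical systems}, Invent. Math. 160 (2005), 453--499.
\bibitem{Kat} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).
\bibitem{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985).
\bibitem{LuY} C. Luo and D. Yang, \emph{Symbolic extension of $\mathcal C^{1,\alpha}$ maps in arbitrary dimensions}, arXiv:2608.05701.
\bibitem{Mis} M. Misiurewicz, \emph{A short proof of the variational principle for a $\mathbb Z_+^N$ action on a compact space}, Ast\'erisque 40 (1976).
\bibitem{Rue} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978).
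\bibitem{Tsu} M. Tsujii, \emph{Regular points for ergodic Sinai measures}, Trans. Amer. Math. Soc. 328 (1991).
\bibitem{Yom} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).
\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}

\end{document}
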